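# Second-order spectral convergence of nearest-neighbour graphs with fixed k

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sample $n$ points from a smooth positive density on a closed $d$-manifold, $d\ge2$, and join each point to its $k$ nearest neighbours, where $k\ge k_0(d)$ is *fixed*. We prove that the rescaled Laplacian eigenvalues of the giant component converge to those of a Laplace–Beltrami operator at the rate $n^{o(1)}(n^{-2/d}+n^{-1/2})$. Eigenvectors converge uniformly at the rate $n^{-1/d+o(1)}$. The same holds for uniformly sampled geometric graphs at every fixed mean degree above the percolation threshold. For $d\le4$, no estimator has a better eigenvalue exponent. The eigenvector exponent is exact for these graphs in every dimension.

## 1. Introduction

### 1.1 Results

Let $M\subset\mathbb R^D$ be a smooth, closed, connected submanifold of dimension $d\ge2$. Draw $n$ independent points from a smooth positive density $\rho$ on $M$. We consider two unweighted graphs, with $k$ and $b$ independent of $n$.

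* **The $k$-NN graph.** Each point selects its $k$ nearest neighbours in $\mathbb R^D$. Two points are joined if either selects the other. The mutual graph, which requires both selections, is also allowed.
* **The geometric graph**, for constant $\rho$. Each point selects all points within distance $b(n\rho)^{-1/d}$.

Let $V$ be the largest component. Choose either $m=1$ or $m=\deg$, and put
$$Lv(x)=\frac1{m(x)}\sum_{y\sim x}\big(v(x)-v(y)\big),\qquad \|v\|^2=\frac{\sum_V mv^2}{\sum_Vm}.$$
These are the unnormalized and random-walk Laplacians. The limit operator is
$$\mathcal L=-\rho^{-1}\operatorname{div}\big(\rho^{1-2/d}\nabla\,\cdot\,\big),$$
the Laplace–Beltrami operator of the induced metric multiplied by $\rho^{2/d}$. Its eigenvalues are $0=\lambda_0<\lambda_1\le\cdots$.

We need a percolation condition. Write $Q(z,s)=z+[-s,s]^d$. A vertex is *$s$-large* if a path joins it to a point at distance greater than $s$. Let $U(z,s)$ be the event that both of the following hold.

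* **(U1)** Every ball of radius $s/10$ centred in $Q(z,20s)$ contains more than $k$ points. For geometric graphs, read $k=1$.
* **(U2)** $Q(z,s)$ contains an $s$-large vertex, and any two $s$-large vertices in $Q(z,3s)$ are joined by a path in $Q(z,10s)$.

**Condition (P).** For the graph built on a unit Poisson process in $\mathbb R^d$, $\limsup_{s\to\infty}\mathbb P(U(0,s))=1$.

Section 2 shows that (P) holds for every $k\ge k_0(d)$ and for every $b$ above the percolation threshold.

**Theorem 1.** *Assume (P). There is $\sigma\in(0,\infty)$, depending only on $d$, the graph rule and the choice of $m$, with the following property. Fix $j\ge1$ and $\gamma,A>0$. For all large $n$, with probability at least $1-n^{-A}$,*
$$\big|n^{2/d}\lambda_j(L)-\sigma\lambda_j\big|\le n^{\gamma}\big(n^{-2/d}+n^{-1/2}\big).$$
*On the same event, every unit eigenvector $v$ for $\lambda_j(L)$ satisfies*
$$\max_{x\in V}|v(x)-u(x)|\le n^{\gamma-1/d}$$
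*for some $u$ with $\mathcal Lu=\lambda_ju$ and $\int u^2\rho=1$.*

**Theorem 2.** *Assume also that $\lambda_j$ is simple, with normalized eigenfunction $u$.*

1. *No estimator of $\lambda_j$ has error $o_{\mathbb P}(n^{-1/2})$ at every smooth density near $\rho$, even if $M$ is known.*
2. *With probability tending to one, $\|v\pm u\|\ge n^{-1/d}(\log n)^{-C}$ for both signs.*

We do not prove that the exponent $2/d$ is optimal for $d\ge5$, or that (P) holds for every $k$ at which the graph percolates. Manifolds with boundary are not treated.

### 1.2 Previous results

Shi and Sun [SS] proved a rate of spectral convergence for point-cloud Laplacians. They noted that it might not be optimal and pointed to random samples as the next problem. The best later results known to me are below, with logarithmic factors omitted. The limit operators agree up to a constant when $\rho$ is constant.

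| Source | Graph and setting | Mean degree | Eigenvalue error |
|---|---|---|---|
| Calder–García Trillos [CG] | $k$-NN, manifold | $n^{4/(d+4)}$ | $n^{-1/(d+4)}$ |
| García Trillos–Li–Venkatraman [GLV], Divol [D] | kernel graph, manifold | $n^{4/(d+4)}$ | $n^{-2/(d+4)}$ |
| Armstrong–Venkatraman [AV] | geometric graph, Euclidean domain, constant density | bounded | $n^{-1/d}$ |
| Theorem 1 | $k$-NN or geometric, manifold | bounded | $n^{-\min(2/d,\,1/2)+o(1)}$ |

The new eigenvalue exponent is better than each earlier one in every dimension. To my knowledge, even consistency was unknown for fixed $k$; the results of [CG] need $k\gg\log n$. The minimax lower bound in [GLV] includes the $H^1$ error of eigenfunctions, so it does not conflict with Theorem 1.

Armstrong and Venkatraman point out that the second-order convergence observed numerically for sparse graphs on the sphere lacks an analytical explanation. At bounded mean degree, Theorem 1 proves it for eigenvalues, up to the sampling error $n^{-1/2}$ and a factor $n^{o(1)}$. Theorem 2 rules it out for eigenvectors.

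Chaubet and Divol [CD] reach the rate $n^{-1/2}$ with a different estimator on a *known* manifold. Bae and Polonik [BP] leave the unknown-manifold case open. For $d\le4$, the ordinary $k$-NN graph attains this exponent without knowledge of $M$.

### 1.3 Method and conventions

Averaging the resolvent $S_T=(1+TL)^{-1}$ gives a deterministic Markov operator on $M$. It satisfies an exact Riccati equation in $T$, whose forcing is a covariance localized at $\sqrt T$ interpoint spacings. We expand this covariance about the flat model, where reflection symmetry removes its first-order term. Each dyadic range of $T$ then contributes an error $n^{-2/d+o(1)}$. Since a loss of $n^{o(1)}$ is allowed, *qualitative* homogenization supplies all the regularity needed.

The proof borrows Avellaneda and Lin's compactness method [AL], Armstrong and Dario's coarse-graining of clusters [AD], the Hilbert-space corrector [KV], and Gloria and Otto's sensitivity estimates [GO]. Averaged resolvents were studied by Bourgain [B].

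A quantity is *negligible* if it is $O(n^{-A})$ for every $A$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. It suffices to prove Theorem 1 for a Poisson process of intensity $n\rho$, since conditioning on $n$ points costs a factor $O(\sqrt n)$.

Countably many w.o.p. events have a w.o.p. diagonal intersection. We may therefore argue by compactness along deterministic sequences of configurations that eventually satisfy each of countably many such events.

Fix a small $\gamma>0$ and set
$$\varepsilon=n^{-1/d},\qquad \ell=n^\gamma,\qquad T_*=\varepsilon^{-2}\ell^{-8}.$$
Write $X\preceq a$, or $X=\tilde O(a)$, if $|X|\le\ell^Ca$ w.o.p., with $C$ **independent of $\gamma$**. Such losses are harmless because $\gamma$ is arbitrary. Estimates are uniform in $T$, in positions, and over the local models defined next.

## 2. Local models and percolation

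For $1\le T\le T_*$ put
$$R=\ell^3\sqrt T,\qquad \delta=(\varepsilon R)^2\le\ell^{-2}.$$
Write $B_r=B(0,r)$ and $Q_r=Q(0,r)$. A *local model* consists of:

* the Euclidean metric $d_0$ on $B_{10R}\subset\mathbb R^d$, and a metric $d_1$ with $d_0\le d_1\le(1+C\delta)d_0$;
* a Poisson process on $B_{10R}\times\{0,1\}$ whose spatial intensity is $1+O(\sqrt\delta)$;
* a bounded number of deterministic *added points*, also marked $0$ or $1$.

A point with mark $i$ selects its neighbours using $d_i$. Edges longer than $\ell$ are deleted. In a local model, $V$ denotes the set of $\ell$-large vertices, and $m=0$ off $V$. Thus edges, $V$ and $m$ are determined by the configuration within distance $C\ell$. We ignore null sets of positions that produce ties.

By Poisson tail bounds, w.o.p. all edges have length $O(\log n)$ and all degrees are at most $(\log n)^C$. The *infinite model* is the untruncated graph on a unit Poisson process in $\mathbb R^d$, with $V$ the union of its infinite components.

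Take $s\ge10$, and $s\ge b$ for geometric graphs. On (U1), every edge meeting $Q(z,15s)$ has length at most $s$. Indeed, suppose $y$ selects $x$ along a longer edge. Centre a ball of radius $s/10$ on that edge, at distance $s/2$ from its endpoint in the cube. This ball contains $k$ points other than $y$ that are closer to $y$ than $x$ is, in either metric, since $\delta\ell\to0$. This is a contradiction. It follows that $U(z,s)$ is determined by the configuration in $Q(z,21s)$.

Let $p(s)$ be the supremum of $\mathbb P(U(z,s)^c)$ without added points, over those $z$ for which $Q(z,30s)$ lies in the domain.

**Lemma 3.** *There is an integer $K$, depending only on $d$ and the number of added points, such that*
$$\mathbb P(U(z,Ks)^c)\le(CK)^{2d}p(s)^2$$
*whenever $Q(z,30Ks)$ lies in the domain. This holds with or without the added points.*

*Proof.* Call a site $z'\in(z+s\mathbb Z^d)\cap Q(z,21Ks)$ bad if $U(z',s)$ fails. Choose $N$ so that any $N$ sites include two whose cubes $Q(\cdot,21s)$ are disjoint and contain no added point. By independence, it suffices to show that fewer than $N$ bad sites imply $U(z,Ks)$ when $K$ is large.

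Every ball of radius $C_Ns$ centred in $Q(z,20Ks)$ contains the ball of radius $s/10$ about a good site. This gives (U1). It also shows that edges meeting $Q(z,6Ks)$ have length at most $10C_Ns$.

Among the sites in $Q(z,6Ks)$, let $\Gamma$ be the union of the coordinate hyperplanes containing no bad site. Since $d\ge2$, $\Gamma$ is connected, and it omits at most $N^d$ sites. By (U2), all $s$-large vertices within sup-distance $s$ of $\Gamma$ are connected inside $Q(z,7Ks)$. They include a $Ks$-large vertex in $Q(z,Ks)$.

Finally, a path travelling distance $Ks$ from $Q(z,3Ks)$ visits more than $N^d$ lattice cells. It therefore visits a cell of $\Gamma$ at an $s$-large vertex. This proves (U2). ∎

Put $s_i=K^is_0$. If $p(s_0)\le\frac12(CK)^{-2d}$, iteration gives
$$\mathbb P(U(z,s_i)^c)\le2^{-2^i}\qquad(i\ge1).\tag{1}$$

**Verification of (P).** For $k$-NN graphs, take $s_0=C_dk^{1/d}$ with $C_d$ large. Tile $Q(0,30s_0)$ by cubes of side $c_dk^{1/d}$ with $c_d$ small. As $k\to\infty$, with probability tending to one, each of these boundedly many cubes contains between half and twice its expected number of points. Then (U1) holds. Points in the same or adjacent cubes of $Q(0,20s_0)$ select each other, which gives (U2). So (1) applies for $k\ge k_0(d)$.

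For supercritical geometric graphs we use a theorem of Penrose and Pisztora [PP; P, Chapter 10]. For every $c>0$, with probability tending to one, the graph in a cube of side $s$ has a crossing component and no other component of diameter above $cs$. Applying this to $Q_s$ and $Q_{10s}$ gives (P).

**Lemma 4.** *Assume (P). In a local model there are variables $\tau_z\ge10$, determined within distance $C\ell$ of $z$, with $\mathbb P(\tau_z>t)\le Ce^{-t^c}$ and the following properties.*

1. *W.o.p., for every $z\in\mathbb Z^d\cap B_{9R}$, the set $V$ meets $Q(z,\tau_z)$. Any two vertices of $V\cap Q(z,3\tau_z)$ are joined inside $Q(z,10\tau_z)$. Edges meeting this last cube have length at most $\tau_z$.*
2. *For fixed $t$, the recentred law of the points, edges and $V$ in $Q(z,t)$ converges in total variation to that of the infinite model. This is uniform over $z\in B_{9R}$ with no added point within $C\ell$. It remains true if a point is added at $z$ in both models.*

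*Part 1 also holds almost surely, for all $z\in\mathbb Z^d$, in the infinite model.*

*Proof.* On a bounded window, the Poisson processes can be coupled to agree with probability $1-o(1)$. Their distance comparisons then also agree with probability $1-o(1)$. Hence (P) gives a fixed $s_0$ for which (1) holds in all local models, for large $n$.

Let $U^+(z,s_i)$ require $U(z',s_i)$ for every $z'\in(z+s_i\mathbb Z^d)\cap Q(z,3s_{i+1})$. On this event, every $s_i$-large vertex in $Q(z,3s_i)$ is $s_{i+1}$-large.

Let $s_I\le\ell<s_{I+1}$. Define $\tau_z$ as the least $s_i$ such that $U^+(z,s_l)$ holds for all $i\le l\le I$. The tail bound follows from (1). For $\tau_z\le s_i\le s_I$, a point of $Q(z,3s_i)$ belongs to $V$ exactly when it is $s_i$-large. Both assertions follow. In the infinite model take $I=\infty$. ∎

Let $N_z$ be $\tau_z$ plus the number of points in $Q(z,10\tau_z)$. It has stretched exponential tails, so w.o.p. $\max_zN_z\le(\log n)^C$.

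We will use the following **averaging principle**. Suppose lattice-indexed variables are w.o.p. bounded by $\ell$ and determined within distance $C\ell$. Then w.o.p. their average on every cube of side at least $\ell^3$ is within $o(1)$ of its mean. To see this, truncate, split the lattice into $(C\ell)^d$ classes of independent variables, and apply Hoeffding's inequality. In particular, for each fixed $p$, w.o.p. on all such cubes in $B_{9R}$,
$$\operatorname{avg}N_z^p\le C_p.\tag{2}$$

## 3. A gradient estimate

Write $\nabla w$ for edge differences and $|\nabla w|(x)$ for their largest absolute value at $x$. Let $\mathcal E_B(w)=\sum(\nabla w)^2$, summed over the edges of $V$ inside $B$.

**Proposition 5.** *W.o.p., for all $x\in V\cap B_{7R}$, all $\ell\le r\le R$, and all $w$ harmonic on $V\cap B(x,r)$,*
$$|\nabla w|(x)^2\preceq r^{-d}\mathcal E_{B(x,r)}(w).$$

*Proof.* **Step 1: compactness.** For $z\in\mathbb Z^d$, let $\hat w(z)$ be the value of $w$ at the vertex of $V$ nearest to $z$ in the sup norm. Extend $\hat w$ multilinearly.

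Let $o_z$ be the oscillation of $w$ on $V\cap Q(z,3\tau_z)$. On $Q(z,2)$, both $|\nabla\hat w|$ and $|w(x)-\hat w(x')|$ are at most $Co_z$. Lemma 4 gives $o_z^2\le N_z\mathcal E_{Q(z,10\tau_z)}(w)$. For each $x$, the sum of $\tau_z^{-d-1}$ over those $z$ with $x\in Q(z,10\tau_z)$ is bounded by a constant. Translating the cube under consideration to the origin, we get for $r\ge\ell^4$
$$\sum_{z\in Q_{3r/2}}N_z^{-d-2}o_z^2\le C\mathcal E_{Q_{2r}}(w).$$

Fix $1<q<2<p$ such that $W^{1,q}(Q_1)$ embeds compactly in $L^p(Q_1)$. Suppose $\mathcal E_{Q_{2r}}(w)\le r^d$. Put $h_r=\hat w(r\,\cdot)/r$ and $\omega(x)=\sum_{y\sim x}(1+|x-y|^2)$. Hölder's inequality and (2) give
$$\|\nabla h_r\|_{L^q(Q_1)}\le C.\tag{3}$$
They also give, for each fixed continuous $g$ and cube $Q'\subset Q_1$,
$$r^{-d}\sum_{x\in V\cap rQ'}\omega(x)\,|w(x)/r-g(x/r)|^2\le C\|h_r-g\|_{L^p(Q')}^2+o(1).\tag{4}$$
Here replacing $w$ by $\hat w$ costs at most $r^{-d-2}\sum N_z^Co_z^2=o(1)$.

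After subtracting constants, a subsequence of $h_r$ converges to some $h$, strongly in $L^p$ and weakly in $W^{1,q}$. By the ergodic theorem, these conclusions also hold almost surely in the infinite model as $r\to\infty$.

**Step 2: correctors in the infinite model.** Give stationary antisymmetric edge fields the norm
$$\|\Phi\|^2=\tfrac12\,\mathbb E\sum_{x\in V\cap[0,1]^d}\sum_{y\sim x}\Phi(x,y)^2.$$
Consider the gradients $\nabla\varphi$, where $\varphi(x)$ is a bounded function of the points in a bounded window, seen from $x$. Let $\Phi_i$ be the projection of $\nabla x_i$ onto their orthogonal complement.

By stationarity and orthogonality, $\sum_{y\sim x}\Phi_i(x,y)=0$ at every vertex. By isotropy, $\langle\Phi_i,\nabla x_l\rangle=a_0\delta_{il}$. Applying (3) to $x_1+\varphi$, whose rescaled limit is $x_1$, gives $\|\nabla(x_1+\varphi)\|\ge c$. Thus $a_0>0$.

Given $\iota>0$, choose $\varphi_i$ with $\|\nabla(x_i+\varphi_i)-\Phi_i\|\le\iota$. Fix $0\le\zeta\in C_c^\infty((-1,1)^d)$ whose integer translates sum to one. Put $\zeta_z=\zeta((\cdot-z)/s)$ for integer $s$. The value of a function on an edge means the average of its endpoint values. Call $z$ *regular* if, for all $i$ and $w$,
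$$\Big|\sum_{\text{edges}}\zeta_z\nabla(x_i+\varphi_i)\nabla w-a_0\int\zeta_z\,\partial_i\hat w\Big|\le C\iota\,s^{d/2}\mathcal E_{Q(z,2s)}(w)^{1/2}.\tag{5}$$

We claim that almost surely $0$ is regular for all large $s$. Take any sequence with $s\to\infty$ and $\mathcal E_{Q_{2s}}(w)\le s^d$, and pass to a limit $h$ as in Step 1. By the ergodic theorem, replacing $\nabla(x_i+\varphi_i)$ by $\Phi_i$ costs at most $C\iota s^d$. Since $\Phi_i$ is divergence free,
$$s^{-d}\sum\zeta_0\Phi_i\nabla w=-s^{-d}\sum w\,\Phi_i\nabla\zeta_0.$$
For continuous $g$, replacing $w$ by $sg(\cdot/s)$ on the right costs $C\|h-g\|_{L^p}+o(1)$, by (4). After this replacement, the ergodic theorem gives the limit $-a_0\int g\,\partial_i\zeta$. Letting $g\to h$ gives $a_0\int\zeta\,\partial_ih$, and proves the claim.

**Step 3: limits of harmonic functions are harmonic.** Given $\iota'>0$, fix $s$ so that $0$ is irregular with probability less than $\iota'$. Return to the local model. By Lemma 4(2) and the averaging principle, w.o.p. the irregular sites of $s\mathbb Z^d$ have proportion at most $2\iota'$ in every cube of side at least $\ell^3$.

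Consider a sequence of functions $w$ harmonic on $Q_{2r}$, with $r\ge\ell^4$, energy at most $r^d$, and limit $h$. For $\psi\in C_c^\infty((-1,1)^d)$, test the equation against
$$r\psi(x/r)+\sum_i\varphi_i(x)\,\partial_i\psi(x/r).$$
On edges where $\zeta_z\ne0$, its gradient is $\sum_i\partial_i\psi(z/r)\nabla(x_i+\varphi_i)+o(1)$, uniformly.

Insert $1=\sum_{z\in s\mathbb Z^d}\zeta_z$. Use (5) at regular sites, and Hölder's inequality with (2) and (3) at the others. This gives
$$\Big|a_0\int\nabla h\cdot\nabla\psi\Big|\le C_\psi\iota+C_{\psi,\varphi}\big((\iota')^{1/4}+(\iota')^{1-1/q}\big).$$
Let $\iota'\to0$ and then $\iota\to0$. Thus $h$ is harmonic, and (3) gives $|\nabla h|\le C$ on $Q_{1/2}$.

**Step 4: iteration.** If $w$ is harmonic on the support of a cutoff $\chi$, then
$$\mathcal E(\chi w)=\sum_{\text{edges }xy}w(x)w(y)\big(\chi(x)-\chi(y)\big)^2.$$
Fix $\vartheta<1/10$. Apply this identity to $w-rh(0)$, with a cutoff between $Q_{\vartheta r}$ and $Q_{2\vartheta r}$. Then (2), and (4) with $g=h$ on $Q_{3\vartheta}$, give $\limsup r^{-d}\mathcal E_{Q_{\vartheta r}}(w)\le C\vartheta^d$.

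Hence there is $C_1$, **independent of $\vartheta$**, such that w.o.p.
$$\mathcal E_{Q_{\vartheta r}}(w)\le C_1\vartheta^d\mathcal E_{Q_{2r}}(w)$$
for all these cubes and harmonic functions. Iterate down to scale $\ell^4$. The energy density grows by at most $(2^dC_1)^{\log n/\log(2/\vartheta)}$, which is at most $\ell$ for $\vartheta$ small in terms of $\gamma$. Passing from scale $\ell^4$ to a single edge costs a fixed power of $\ell$. ∎

## 4. The effect of adding points

Let $H_0$ be the unnormalized Laplacian on $V$. Put
$$H=H_0+m/T,\qquad G=H^{-1},\qquad S=(1+TL)^{-1}=Gm/T.$$
The operator $S$ is Markov.

W.o.p. the spectrum of $L$ lies in $[0,\ell]$. On this interval, Chebyshev approximation gives a polynomial of degree $\lceil\ell\sqrt T\rceil$ within $Ce^{-c\sqrt\ell}$ of $(1+T\lambda)^{-1}$. This yields **locality**: up to negligible errors, $S(x,\cdot)$ is supported in $B(x,R/\ell)$ and is determined by the graph on $V$ there.

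Set $\kappa_i(x,y)=(1+|x-y|)^{i-d}$. For integrals and convolutions over $B_{10R}$, dyadic summation gives
$$\int\kappa_0\preceq1,\qquad\int\kappa_1\preceq R,\qquad\kappa_1^2\le\kappa_0,\qquad\kappa_1*\kappa_0\preceq\kappa_1.\tag{6}$$
The third inequality uses $d\ge2$.

**Lemma 6.** *W.o.p., on $B_{3R}$,*
$$G\preceq\kappa_2,\qquad\nabla_xG\preceq\kappa_1,\qquad\nabla_x\nabla_yG\preceq\kappa_0.$$

*Proof.* Put $Xw=(\nabla w,\sqrt{m/T}\,w)$, so that $H=X^*X$. Suppose $Hw=0$ on $B(x,r)$, where $x\in B_{6R}$ and $\ell^2\le r\le R$. We first show that
$$|Xw|(x)\preceq N,\qquad\text{where }N^2=r^{-d}\sum_{B(x,r)}|Xw|^2.\tag{7}$$
We use the inequality $\sum v^2\preceq t^2\mathcal E(v)$ for $v$ supported in a ball of radius $t\ge\ell$ inside $B_{8R}$. It follows from the lattice Poincaré inequality for $\hat v$ and the bounds on $o_z$.

The function $|w|$ is subharmonic, so it is bounded by its harmonic replacement $h$ in $B(x,r/2)$. Replacement does not increase energy, so Proposition 5 gives $|\nabla h|\preceq N$ on $B(x,r/3)$. By the Poincaré inequality, the root mean square of $h$ there is $\preceq(r+\sqrt T)N$. Hence $|w|\preceq\sqrt TN$ and $|H_0w|\preceq N/\sqrt T$ on $B(x,r/4)$.

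Let $h_i$ be the harmonic replacement of $w$ in $B(x,r_i)$, where $r_i=2^{-i}r/4$, stopping at $r_i\asymp\ell$. The Poincaré inequality gives
$$\mathcal E(w-h_i)\preceq r_i^{d+2}N^2/T\preceq r_i^dN^2.$$
Apply Proposition 5 to $h_0$ and to each $h_{i+1}-h_i$. Bound the last remainder by its energy. Summing these $O(\log n)$ terms proves (7).

The operator $\Pi=XGX^*$ is an orthogonal projection. Let $e,e'$ be edges in $B_{6R}$ at distance $20r$, with $r\ge\ell^2$. Apply (7) near $e$ to $GX^*g$, for $g$ supported within $r$ of $e'$. By duality, $\Pi(e,\cdot)$ has $\ell^2$ norm $\preceq r^{-d/2}$ on that ball. Applying (7) near $e'$ now gives $\Pi(e,e')\preceq r^{-d}$. At shorter distances use $|\Pi(e,e')|\le1$. This proves the third bound.

For the other bounds, sum once, and then again, along a path following a ray away from the other variable for distance $R$. Lemma 4 supplies such a path with $\preceq1$ edges per unit length. By locality, the value at its far end is negligible. ∎

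For $1$-Lipschitz $f$, put $w=Sf$. Since $S1=1$, Lemma 6 and locality give, on $B_{5R/2}$,
$$w-f\preceq R,\qquad|\nabla w|(x)\preceq T^{-1}\sum_y\kappa_1(x,y)|x-y|\preceq1.\tag{8}$$

To compare configurations, extend $H$ to a finite set containing all their points. Attach each point outside $V$ to its nearest vertex of $V$ by a pendant edge, giving that point zero mass. If there is no such vertex within $\ell$, leave the point isolated with unit mass in $H$. W.o.p. this last case does not occur in $B_{8R}$.

The extension is invertible, its entries are determined within distance $C\ell$, and it leaves $G$ and $w$ unchanged on $V$. A pendant point inherits the values of its neighbour, except that $G$ gains $1$ on its diagonal.

Let $D_zF$ denote the change in $F$ when the marked point $z$ is added.

**Lemma 7.** *For $y\in B_R$ and each fixed $j\ge1$,*
$$D_{z_1}\!\cdots D_{z_j}w(y)\preceq\sum\kappa_1(y,z_1)\kappa_0(z_1,z_2)\cdots\kappa_0(z_{j-1},z_j),$$
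*where the sum is over orderings of the $z_i$. The same bound holds for $G(y,0)$ with an additional factor $\kappa_1(z_j,0)$.*

*Proof.* By locality, assume all $z_i\in B_{2R}$. A *probe at $z$* is a vector $\delta_a-\delta_{a'}$ or $T^{-1/2}\delta_a$, with $a,a'$ within $C\ell$ of $z$. For probes $\pi,\pi'$ at $z,z'$, Lemma 6 and (8) give
$$\pi^{\mathsf T}G\pi'\preceq\kappa_0(z,z'),\qquad(G\pi)(y)\preceq\kappa_1(y,z),\qquad\pi^{\mathsf T}(w-f)\preceq1.\tag{9}$$

Write $H\psi=F$, where $(\psi,F)$ is $(w-f,-H_0f)$ or $(G\delta_0,\delta_0)$. For an index set $I$, let $D_I=\prod_{i\in I}D_{z_i}$. A superscript $I$ means that these points have been added. The product rule gives
$$H^ID_I\psi=D_IF-\sum_{\emptyset\ne J\subset I}(D_JH)^{I\setminus J}D_{I\setminus J}\psi.$$

The matrix $D_JH$ vanishes unless the points indexed by $J$ lie within $C\ell$ of each other. In that case it is a combination of matrices $\pi\pi^{\mathsf T}$, with probes at those points and total coefficient $\preceq1$. Likewise, $D_IF$ vanishes unless the points indexed by $I$ form such a cluster, and it is then a combination of probes.

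Factors $\kappa_0$ within a cluster can be inserted at the cost of a power of $\ell$. Apply $G^I$ and use (9). Induction on $|I|$ bounds $\pi^{\mathsf T}D_I\psi$, for a probe at $z$, by the asserted chains with first factor $\kappa_0(z,z_1)$. Evaluating at $y$ instead gives the first factor $\kappa_1(y,z_1)$. ∎

Call a functional $F$ *summable of size $a$* if, for each $j\ge0$ and in every local model,
$$D_{z_1}\!\cdots D_{z_j}F\preceq c_j(z_1,\dots,z_j),\qquad\int c_j\preceq a.$$
The majorants $c_j$ must be deterministic and constant on products of unit cubes. Only a bounded range of $j$ will be used. Since local models allow added points, the product rule shows that sizes multiply under products. Lemma 7, (6) and (8) give the following sizes, for $y\in B_R$.

| $F$ | size of $F$ | size of $D_zF$ |
|---|---|---|
| $m(y)$ | $1$ | $\kappa_0(y,z)$ |
| $w(y)-f(y)$ | $R$ | $\kappa_1(y,z)$ |
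| $G(y,0)$ | $1$ | $\kappa_1(y,z)\kappa_1(z,0)$ |

## 5. Changing the density and the metric

For a Poisson process $\eta$ of finite intensity $\nu$, we use the Mecke and perturbation formulas [LP, Chapters 4 and 19]:
$$\mathbb E\sum_{z\in\eta}F(z,\eta)=\int\mathbb EF(z,\eta+\delta_z)\,\nu(dz),\qquad\partial_t\mathbb E_{\nu+th}F=\int\mathbb E_{\nu+th}D_zF\,h(dz).\tag{10}$$
Our functionals grow at most polynomially in $n$ and the number of points. So these formulas apply, and exceptional events contribute negligibly to all moments.

Write $\eta=\eta_0+\eta_1$ and $\eta^s=\eta_0+\eta_2$, with independent parts of intensities $s\nu$, $(1-s)\nu$ and $(1-s)\nu$. We regard the three parts as one coloured Poisson process. Differentiating in $s$ with (10) gives the covariance identity
$$\operatorname{Cov}(F,F')=\int_0^1\!\!\int\mathbb E\big[D_zF(\eta^s)\,D_zF'(\eta)\big]\,\nu(dz)\,ds.\tag{11}$$

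Put $\mathring F=F-\mathbb EF$. For even $p$, take $F'=\mathring F^{p-1}$ in (11). Hölder's inequality and the bound $|D_zF'|\le p|D_zF|(|\mathring F|+|D_zF|)^{p-2}$ give
$$\|\mathring F\|_p\le C_p\Big[\Big(\int\|D_zF\|_p^2\,\nu(dz)\Big)^{1/2}+\sup_z\|D_zF\|_p\Big].\tag{12}$$

Now consider local models whose added points, called *roots*, are the origin and possibly a point $y\in B_R$. A deterministic quantity $\Theta$ is *stable of size $a$* if it has two properties.

* **(S1)** Along a segment $\nu+th$ of admissible intensities, $\partial_t^j\Theta\preceq a\|h\|_\infty^j$ for $j=0,1,2$. Here $h$ is identified with its density.
* **(S2)** Changing all marks from $1$ to $0$ changes $\Theta$ by $\tilde O(a\,\Delta_y)$. The function $\Delta_y$ has integral $\preceq\delta$ over each unit cube of values of $y$. With only one root, $\Delta_y=\delta$.

Sizes add under sums and multiply under products. We may also divide by a stable quantity of size $1$ that is bounded below by a positive constant.

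**Lemma 8.** *Suppose the functionals below depend on marks only through the graph.*

1. *If $F$ is summable of size $a$, then $\mathbb EF$ is stable of size $a$.*
2. *Suppose $D_zK$ is summable of size $b_1(z)$, and $D_zF$, $D_zF'$ are summable of size $b_2(z)\le1$. Then $\mathbb E\mathring K\mathring F$ and $\mathbb E\mathring K\mathring F\mathring F'$ are stable of size $a=\int b_1b_2$.*

*Proof.* We first represent each quantity as a sum of terms
$$\int\mathbb E\,\Phi_{z_1,\dots,z_i}\;\nu(dz_1)\cdots\nu(dz_i),\qquad i\le2,\tag{13}$$
averaged over interpolation parameters. Here $\Phi$ is a functional of a coloured Poisson process whose intensity is linear in $\nu$. Its differences of order at most two have majorants whose integral in all variables is $\preceq a$.

This is immediate for part 1, and it follows from (11) for the covariance. For the third moment, apply (11) to $K$ and $\mathring F\mathring F'$, using
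$$D_z(\mathring F\mathring F')=D_zF\,D_zF'+\mathring F\,D_zF'+\mathring F'D_zF.$$
The first term has the required form. The second gives the covariance of $F(\eta)$ with $D_zK(\eta^s)D_zF'(\eta)$. The latter functional is summable of size $b_1(z)b_2(z)$. Apply (11) again, to the coloured process, and use $b_2\le1$. The third term is treated in the same way.

By (10), a derivative of (13) either replaces a factor $\nu$ by $h$ or adds one difference integrated against $h$. This proves (S1).

For (S2), give each non-root point mark $1$ with probability $t$, and differentiate in $t$. Afterwards, switch the marks of the roots one at a time. Each resulting term compares the two marks of a single point $z_0$, which is a root or an integration variable.

Such a term vanishes unless $z_0$ sees a *near tie* in the union of the configurations involved. For $k$-NN graphs, this means two points within $2\ell$ whose distances to $z_0$ differ by at most $C\ell\delta$. For geometric graphs, it means a point at distance $b+O(\delta)$.

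Average $y$ and the integration variables over their unit cubes, on which the majorants may be taken constant. Every point except the origin then has a bounded density. A near tie confines one such point to a shell of volume $\preceq\delta$, so it has probability $\preceq\delta$. Summing the majorants proves (S2). ∎

For a quantity $F$ attached to a point $x$, define the weighted Palm average
$$\overline F(x)=\frac{\mathbb E^x[m(x)F(x)]}{\mathbb E^xm(x)},$$
where $\mathbb E^x$ means that $x$ is added. The denominator is bounded below, by Lemma 4(2). Put
$$\bar Sf=\overline{Sf},\qquad Wf=\overline{S^2f}-\bar S^2f.$$

**Lemma 9.** *Let $f,g$ be $1$-Lipschitz. Up to negligible errors, the following are stable:*

* $\Theta_1=\mathbb E^0m(0)$, *of size $1$;*
* $\Theta_2(f)=\bar Sf(0)-f(0)$, *of size $R$;*
* $\Theta_3(f,g)=(\overline{Sf\,Sg}-\bar Sf\,\bar Sg)(0)$, *of size $1$;*
* $\Theta_4(f)=Wf(0)$, *of size $T^{-1/2}$.*

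*Proof.* The first two follow from Lemma 8(1). With $w=Sf$ and $w'=Sg$ evaluated at $0$,
$$\Theta_3=\mathbb E\mathring w\mathring w'+\frac{\mathbb E\mathring m\mathring w\mathring w'}{\Theta_1}-\frac{\mathbb E\mathring m\mathring w\;\mathbb E\mathring m\mathring w'}{\Theta_1^2}.$$
Lemma 8(2) applies, since $\int\kappa_1^2\preceq1$.

For $\Theta_4$, note that $Wf=\overline{S(w-\bar w)}$. Put $K=m(0)G(0,y)/T$ and
$$J(y)=\mathbb E^{0,y}\big[K\,m(y)\,(w(y)-\bar w(y))\big].$$
Let $J_0$ be the corresponding diagonal term, with the single root $y=0$. Mecke's formula and locality give $\Theta_1\Theta_4=J_0+\int_{B_R}J(y)\,\nu(dy)$.

The functional $K$ is summable of size $1/T$. Its difference $D_zK$ is summable of size
$$b_1(z)=T^{-1}\big(\kappa_1(y,z)\kappa_1(z,0)+\kappa_0(z,0)\big).$$
By (6), $\int b_1(z)\kappa_1(y,z)\,dz\preceq\kappa_1(0,y)/T$.

Write $m,w$ for the values at $y$ with both roots present, and $m^-,w^-$ for those with the origin removed. The quantity
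$$c=\mathbb Ew-\bar w(y)=\mathbb E(w-w^-)-\operatorname{Cov}(m^-,w^-)/\mathbb Em^-$$
is stable of size $1$. Moreover,
$$J(y)=\mathbb E\mathring K\mathring m\mathring w+\mathbb Em\;\mathbb E\mathring K\mathring w+c\,\mathbb E\mathring K\mathring m+e\,\mathbb EK,\qquad e=\mathbb E\mathring m\mathring w+c\,\mathbb Em.$$
The first three terms are stable of size $\kappa_1(0,y)/T$, by Lemma 8(2).

If $|y|\le C\ell$, then $e$ is stable of size $1\preceq\kappa_1(0,y)$. Otherwise $m=m^-$, so $e=\mathbb E[m(w-w^-)]$. This is stable of size $\kappa_1(0,y)$ by Lemma 8(1).

Thus $J(y)$ is stable of size $\kappa_1(0,y)/T$. The same expansion shows that $J_0$ is stable of size $1/T$. Integration in $y$ gives the size $R/T\preceq T^{-1/2}$. ∎

## 6. The averaged resolvent on the manifold

Fix $x\in M$. Project a neighbourhood orthogonally onto $T_xM$, and divide lengths by $\varepsilon_x=\varepsilon\rho(x)^{-1/d}$. Over $B_{10R}$ the manifold is a graph of slope $O(\varepsilon R)$. We obtain a local model with all marks $1$, with $d_1$ the rescaled ambient distance, and with intensity
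$$1+\xi\cdot z+O(\delta),\qquad\xi=\varepsilon_x\nabla\log\rho(x).$$

W.o.p., also with added points, its graph and its set $V$ agree on $B_{8R}$ with the global graph and its largest component. The graphs agree because all edges are short. For $V$, apply Lemma 4 in charts centred on an $\varepsilon$-net. The large clusters of overlapping charts join into one component with at least $n(\log n)^{-C}$ vertices. Every other component has diameter $O(\varepsilon\ell)$, and hence $\preceq1$ vertices. By locality, global Palm averages therefore equal their local counterparts up to negligible errors.

On $M$, put $\theta_n(x)=\mathbb E^xm(x)$ and $\langle f,g\rangle=\int fg\,\theta_n\rho$. By Mecke's formula, $\bar S_T$ is a symmetric Markov operator for this inner product, and
$$\langle g,W_Tf\rangle=\int\big(\overline{Sf\,Sg}-\bar Sf\,\bar Sg\big)\,\theta_n\rho.\tag{14}$$

Let $\Theta^0$ be the value of $\Theta$ in the *flat* local model, which has unit intensity and all marks $0$. Define
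$$\theta=\lim_n\Theta_1^0,\qquad\alpha=\lim_n\Theta_2^0(z_1^2/2)\big|_{T=1},\qquad\beta_T=\lim_n\Theta_3^0(z_1,z_1).$$
These limits exist. Indeed, by Lemma 4 and locality, flat models with cutoffs $\ell$ and $\ell'\in[\ell,2\ell]$ give values differing negligibly, uniformly for $T\le T_*$. For the same reason, the limits are reached with negligible error and do not depend on $\gamma$.

Lemma 4 gives $\theta>0$. Lemma 9, used with $T_*\asymp T$, gives $0\le\beta_T\le C_\gamma T^{C\gamma}$. We may therefore define
$$\sigma=\alpha-\int_1^\infty\beta_t\,t^{-2}\,dt.\tag{15}$$

**Proposition 10.** *For fixed smooth $f,g$, uniformly on $M$ and for $1\le T\le T_*$,*
$$\langle g,(1-\bar S_1)f\rangle=\varepsilon^2\alpha\langle g,\mathcal Lf\rangle+\tilde O(\varepsilon^4),\qquad\langle g,W_Tf\rangle=\varepsilon^2\beta_T\langle g,\mathcal Lf\rangle+\tilde O(\varepsilon^4T),\tag{16}$$
$$(1-\bar S_1)f=\varepsilon^2\alpha\mathcal Lf+\tilde O(\varepsilon^3),\qquad W_Tf=\varepsilon^2\beta_T\mathcal Lf+\tilde O(\varepsilon^3\sqrt T).\tag{17}$$

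*Proof.* Let $\Theta$ be one of the quantities in Lemma 9, of size $a$. First change the marks using (S2). Then use (S1) to remove the $O(\delta)$ part of the intensity and to expand along $1+t\xi\cdot z$. This gives
$$\Theta=\Theta^0+\Theta^1(\xi)+\tilde O(a\delta),\qquad\Theta^0\preceq a,\qquad\Theta^1(\xi)\preceq a\varepsilon R.\tag{18}$$
Here $\Theta^1$ is linear in $\xi$. Both $\Theta^0$ and $\Theta^1$ are computed in the flat model. They are thus independent of $x$, and invariant under the simultaneous action of $O(d)$ on $\xi$ and the test functions.

For $\Theta_1$, the reflection $z\mapsto-z$ gives $\Theta_1^1=0$. Taking $T=1$ yields $\theta_n=\theta+\tilde O(\varepsilon^2)$.

In the chart write $f=f(x)+f_1+f_2+f_3$, with $f_1$ linear and $f_2$ quadratic. The Lipschitz constant of $f_i$ is $O(\varepsilon^iR^{i-1})$. Expand $g$ likewise. Reflection gives
$$\Theta_3^0(f_1,g_2)=\Theta_3^0(f_2,g_1)=\Theta_3^1(\xi;f_1,g_1)=0.$$
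Isotropy and (18) therefore give
$$\Theta_3(f,g)=\varepsilon_x^2\beta_T\nabla f\cdot\nabla g+\tilde O(\varepsilon^4T).$$
Insert this in (14) and integrate by parts, using $\theta_n=\theta+\tilde O(\varepsilon^2)$. This proves the second formula in (16).

For the first, put $F_x=(f-f(x))(g-g(x))$. Symmetry and the Markov property give
$$\langle g,(1-\bar S_1)f\rangle=\tfrac12\int(\bar S_1F_x)(x)\,\theta_n\rho.$$
Apply (18) to $\Theta_2(F_x)$ with $T=1$. The quadratic part of $F_x$ contributes $2\alpha\varepsilon_x^2\nabla f\cdot\nabla g$ to $\Theta_2^0$. By reflection it contributes nothing to $\Theta_2^1$, and the cubic part contributes nothing to $\Theta_2^0$. All other terms are $\tilde O(\varepsilon^4)$.

For (17), reflection gives $\Theta_4^0(f_1)=0$. Hence
$$W_Tf(x)=\Theta_4^0(f_2)+\Theta_4^1(\xi;f_1)+\tilde O(\varepsilon^3\sqrt T).$$
By isotropy, the two main terms, as functions of $x$, belong to the fixed space
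$$E_f=\operatorname{span}\{\rho^{-2/d}\Delta_Mf,\ \rho^{-2/d}\nabla\log\rho\cdot\nabla f\}.$$
This space contains $\mathcal Lf$. So $W_Tf-\varepsilon^2\beta_T\mathcal Lf$ lies within $\tilde O(\varepsilon^3\sqrt T)$ of an element of $E_f$.

Test against a fixed basis of $E_f$ and use (16). Since $\varepsilon^4T\le\varepsilon^3\sqrt T$, that element is itself $\tilde O(\varepsilon^3\sqrt T)$. This proves the second formula in (17). The same argument with $\Theta_2$ and $T=1$ proves the first. ∎

## 7. Proof of Theorem 1

**Step 1: the Riccati equation.** Put $A_T=(1-S_T)/T=L(1+TL)^{-1}$. Then $\partial_TA_T=-A_T^2$. Averaging gives the exact identity
$$\partial_T\bar A_T=-\bar A_T^2-T^{-2}W_T.\tag{19}$$

Fix $u$ with $\mathcal Lu=\lambda u$, and define
$$q_T=\frac{\varepsilon^2\sigma\lambda}{1+T\varepsilon^2\sigma\lambda}+\varepsilon^2\lambda\int_T^\infty\frac{\beta_t}{t^2}\,dt.$$
The integral is $\preceq1/T$. Together with (15), this gives $|q_T|\le C\varepsilon^2$ and
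$$q_1=\varepsilon^2\alpha\lambda+O(\varepsilon^4),\qquad q_T'=-q_T^2-\varepsilon^2\lambda\beta_TT^{-2}+\tilde O(\varepsilon^4/T).$$

Set $r_T=\bar A_Tu-q_Tu$. By (19) and Proposition 10,
$$r_T'=-(\bar A_T+q_T)r_T+e_T,$$
where
$$\|e_T\|_\infty\preceq\varepsilon^3T^{-3/2},\qquad\langle u,e_T\rangle\preceq\varepsilon^4/T,\qquad\|r_1\|_\infty\preceq\varepsilon^3,\qquad\langle u,r_1\rangle\preceq\varepsilon^4.$$

The operator $-\bar A_T=(\bar S_T-1)/T$ is a Markov generator, so its evolution contracts the sup norm. Also $\int_1^{T_*}|q_T|\,dT\le C$. Hence $\|r_T\|_\infty\preceq\varepsilon^3$. By symmetry of $\bar A_T$,
$$\partial_T\langle u,r_T\rangle=-2q_T\langle u,r_T\rangle-\langle r_T,r_T\rangle+\langle u,e_T\rangle.$$
Since $T_*\varepsilon^6\le\varepsilon^4$, we conclude that
$$\|r_{T_*}\|_\infty\preceq\varepsilon^3,\qquad\langle u,r_{T_*}\rangle\preceq\varepsilon^4.\tag{20}$$

**Step 2: fluctuations.** From now on $T=T_*$. Put
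$$\hat A=\varepsilon^{-2}A_{T_*},\qquad\chi(t)=\frac t{1+\ell^{-8}t},\qquad a=\chi(\sigma\lambda),\qquad(f,g)_n=\frac1{\theta n}\sum_Vmfg.$$
Then $\hat A=\chi(\varepsilon^{-2}L)=\ell^8(1-S)$, and $\varepsilon^{-2}q_{T_*}=a+\tilde O(\varepsilon^2)$.

In the chart at $x$, Lemma 7 gives $D_zSu(x)\preceq\varepsilon\kappa_1(0,z)$. By (6) and (12), $Su(x)-\bar Su(x)\preceq\varepsilon$ when $x$ is added. Mecke's formula makes this bound simultaneous over $V$. With (20),
$$\max_V|(\hat A-a)u|\preceq\varepsilon.\tag{21}$$

Next let $F=(u,(\hat A-a)u)_n$. By (20) and Mecke's formula, $\mathbb EF\preceq\varepsilon^2$. Adding a point $z$ creates one summand of size $\preceq1/n$. It changes the summand at $x$ by $\preceq(\kappa_0+\varepsilon\kappa_1)/n$ in chart coordinates, and negligibly if $z$ is outside the chart. Summing with (6) gives $D_zF\preceq1/n$. Thus (12) yields
$$(u,(\hat A-a)u)_n\preceq\varepsilon^2+n^{-1/2}.\tag{22}$$

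The same argument gives $(f,g)_n=\int fg\rho+\tilde O(\varepsilon)$ for fixed smooth $f,g$. By linearity and polarization, (21) and (22) hold uniformly on the unit sphere of each fixed eigenspace.

**Step 3: there are no extra eigenvalues.** Write $\hat\lambda_j=\varepsilon^{-2}\lambda_j(L)$. By (21) and the min–max principle, $\limsup\hat\lambda_j\le\max(\sigma,0)\lambda_j$.

Cover $M$ by balls $O_i$ of radius $\sqrt\varepsilon$ centred on a maximal $\frac12\sqrt\varepsilon$-separated set. In charts they have radius $r\asymp\varepsilon^{-1/2}$. By Lemma 4 and the averaging principle, both the size and the mass of $V\cap O_i$ are $\asymp r^d$. By (3), (4) and the Sobolev inequality, every $v$ admits constants $c_i$ with
$$\sum_{V\cap3O_i}m|v-c_i|^2\le Cr^2\mathcal E_{CO_i}(v).$$
In particular, $r^d|c_i-c_l|^2\le Cr^2\mathcal E_{CO_i}(v)$ for overlapping balls.

Let $\tilde v=\sum c_i\zeta_i$, where $\zeta_i$ is a subordinate partition of unity with $|\nabla\zeta_i|\le C\varepsilon^{-1/2}$. If $v$ is a unit eigenvector with bounded rescaled eigenvalue $\hat\lambda$, these inequalities give
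$$\int|\nabla\tilde v|^2\le C\hat\lambda,\qquad\int\tilde v^2\le C,\qquad\|v-g\|\le C\|\tilde v-g\|_{L^2}+o(1)$$
for every fixed smooth $g$.

Apply Rellich's theorem to the first $j+1$ eigenvectors. Along a subsequence, $\tilde v_i\to f_i$ in $L^2$ and $\hat\lambda_i\to t_i$. By the last inequality, inner products pass to the limit, so the $f_i$ are orthonormal in $L^2(\rho)$.

If $\sigma\le0$, then $t_1=0$. Both $f_0$ and $f_1$ would be constant, which is impossible. Hence $\sigma>0$.

Testing (21) against $v_i$ gives $(t_i-\sigma\lambda)\int f_iu\rho=0$ for every eigenpair $(\lambda,u)$ of $\mathcal L$. So $f_i$ is an eigenfunction of $\sigma\mathcal L$ with eigenvalue $t_i$, and $t_j\ge\sigma\lambda_j$. We have shown that $\hat\lambda_j=\sigma\lambda_j+o(1)$ w.o.p., for each fixed $j$.

**Step 4: eigenvalues.** Let $E$ be the eigenspace of $\lambda=\lambda_j$. By Step 3, exactly $\dim E$ eigenvalues of $\hat A$ lie within $o(1)$ of $a$, and the rest stay a fixed distance away. Let $P$ be the spectral projection for this cluster.

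For unit $u\in E$, (21) gives $\|u-Pu\|\preceq\varepsilon$. So $P$ maps $E$ bijectively onto its range, and is nearly isometric there. By (21) and (22),
$$(Pu,(\hat A-a)Pu)_n=(u,(\hat A-a)u)_n-(u-Pu,(\hat A-a)u)_n\preceq\varepsilon^2+n^{-1/2}.$$
Every eigenvalue in the cluster is therefore $a+\tilde O(\varepsilon^2+n^{-1/2})$. The map $\chi^{-1}$ is uniformly Lipschitz on bounded intervals, so the eigenvalue bound follows.

**Step 5: eigenvectors.** Let $v=Pu$ be a unit eigenvector in the cluster, with $u\in E$ and $\hat Av=a'v$. Put $e=v-u$. Then $\|e\|\preceq\varepsilon$ and $\max_V|(\hat A-a')e|\preceq\varepsilon$. Hence
$$Se=(1-\ell^{-8}a')e+\tilde O(\varepsilon)\qquad\text{uniformly on }V.$$

Lemma 6 gives $S(x,y)\preceq\kappa_2(x,y)/T_*$ in charts. Take $r=\varepsilon^{-1}\ell^{-C'}$, with $C'$ large and independent of $\gamma$. The mass of $S(x,\cdot)$ within distance $r$ is then at most $1/2$, and its other entries are $\preceq1/n$. Therefore
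$$\max|Se|\le\tfrac12\max|e|+\ell^C\|e\|.$$
Combining the last two displays gives $\max|e|\preceq\varepsilon$. Finally $\int u^2\rho=1+\tilde O(\varepsilon)$, so $u$ can be normalized within the same error. ∎

## 8. Proof of Theorem 2

**Part 1.** Let $\rho_t=(1+th)\rho$, with $h$ smooth and $\int h\rho=0$. Differentiating the Rayleigh quotient gives
$$\partial_t\lambda_j\big|_{t=0}=\int h\,\big[(1-\tfrac2d)\rho^{-2/d}|\nabla u|^2-\lambda_ju^2\big]\rho.$$
The bracket is negative at a maximum of $|u|$ and nonnegative at a zero of $u$. It is therefore nonconstant, and we can choose $h$ so that $|\partial_t\lambda_j|\ge c>0$ on an interval about $0$.

The Hellinger affinity of $\rho_t^{\otimes n}$ and $\rho_{t+n^{-1/2}}^{\otimes n}$ is bounded below. For any estimator, let $p_n(t)$ be the probability under $\rho_t$ that its error is at least $cn^{-1/2}/2$. Le Cam's two-point inequality gives
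$$p_n(t)+p_n(t+n^{-1/2})\ge c'>0.$$
Integrate over any smaller interval about $0$. By dominated convergence, $p_n(t)$ cannot tend to zero for every $t$.

**Part 2.** Choose a ball $O\subset M$ on which $\nabla u\ne0$. Around a sample point $x\in O$, the rescaled sample converges locally to a unit Poisson process with a point added at the origin. Hence $\varepsilon_x^{-1}\sum_{y\sim x}(u(y)-u(x))$ converges in law, jointly with the degree, to $\nabla u(x)\cdot\sum_{y\sim0}y$.

This limit is almost surely nonzero when the origin has a neighbour. Indeed, no nonempty finite sum of Poisson points lies in a prescribed hyperplane. By Markov's inequality, with probability tending to one, only $o(n)$ non-isolated vertices in $O$ have $|\sum_{y\sim x}(u(y)-u(x))|\le\varepsilon/\log n$.

By Step 3 above, $V\cap O$ has at least $cn$ vertices. Thus $\|Lu\|\ge\varepsilon(\log n)^{-C}$. On the other hand, $\|Lv\|=O(\varepsilon^2)$ and $\|L\|\le(\log n)^C$. Applying $L$ to $v\pm u$ proves the claim. ∎
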